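\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\Conf}{\mathrm{Conf}}
\DeclareMathOperator*{\colim}{colim}

\swapnumbers
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\numberwithin{equation}{section}

\title{Floer complexes of cotangent bundles\\ and the framed little disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Floer complex of the cotangent bundle of a closed oriented manifold $M$ and the chains on the free loop space of $M$ are equivalent as framed $E_2$-algebras, over any commutative ring. Passing to homology gives the theorem of Abbondandolo and Schwarz on the pair-of-pants product and its Batalin-Vilkovisky refinement by Abouzaid. We also show that the Floer complex is the universal $E_2$-algebra acting on the wrapped complex of a fiber. The proof organizes Floer's equation with moving boundary conditions into one operad and then uses Poincar\'e duality.
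\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{\numberline{}Introduction}

Fix a closed connected oriented manifold $M$ of dimension $n\geq 1$, a point $q_0\in M$ and a commutative ring $R$. The $1$-periodic orbits of a Hamiltonian on $T^*M$ which grows linearly in the fibers generate a Floer complex. Letting the slope tend to infinity, one obtains a complex $\mathbf F^\Lambda(T^*M)$. The orbits which start and end on the fiber $T^*_{q_0}M$ give in the same way a complex $\mathbf F^\Omega(T^*M)$. Throughout the paper signs are twisted by the background class $w_2(M)$. The twist is trivial when $M$ is spin, and the need for it was found by Kragh \cite{Kra18}.

The homology of $\mathbf F^\Lambda(T^*M)$ is that of the free loop space $\Lambda M$, by the work of Viterbo \cite{Vit96}, Salamon and Weber \cite{SW06}, and Abbondandolo and Schwarz \cite{AS06}. The last of these papers counts Floer half-cylinders and half-strips whose boundary projects to a given curve in $M$. In our grading, such counts define chain maps
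\[
\Phi^\Lambda: C_{*+n}(\Lambda M)\to \mathbf F^\Lambda(T^*M),\qquad
\Phi^\Omega: C_*(\Omega M)\to \mathbf F^\Omega(T^*M),
\]
where $\Omega M$ is the space of loops based at $q_0$. In \cite[Theorems A and B]{AS10}, Abbondandolo and Schwarz proved that on homology $\Phi^\Lambda$ takes the loop product of Chas and Sullivan \cite{CS99} to the pair-of-pants product, and $\Phi^\Omega$ takes the Pontrjagin product to the triangle product. They use quadratic Hamiltonians; see \cite{Rit13} for the passage to linear ones.

These results have since been extended in several directions. Abouzaid \cite{Abo15} identified the Batalin-Vilkovisky (BV) algebras on homology, also for non-orientable $M$, and he lifted the statement on based loops to an $A_\infty$-equivalence \cite{Abo12}. Ganatra \cite{Gan13,Gan23} identified symplectic cohomology, as a ring, with the Hochschild cohomology of the wrapped Fukaya category and, as a circle module, with its Hochschild homology. His results apply to $T^*M$ by \cite{Abo11}. Cieliebak, Hingston and Oancea \cite{CHO23} treated the coproduct. The underlying isomorphism has been refined to differential graded coefficients \cite{BDHO24} and to spectra, see \cite{Bla26}.

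A BV algebra is what remains on homology of a {\em framed $E_2$-algebra}, that is, of a homotopy coherent action of the chains on the spaces of genus zero surfaces with one parametrized output and any number of parametrized inputs. Such actions were constructed in Floer theory by Abouzaid, Groman and Varolgunes \cite{AGV24}, and in string topology by Irie \cite{Iri18} and by Brav and Rozenblyum \cite{BR23}; see \cite{CR26} for a Morse theoretical $A_\infty$-model. To our knowledge, the two sides have not been compared at this level.

Let $A=C_*(\Omega M)$ and let $Z(A)$ be its Hochschild cochain complex, which is an $E_2$-algebra by the solution of Deligne's conjecture. Poincar\'e duality identifies $Z(A)$ with $C_{*+n}(\Lambda M)$. The rotation of loops then enhances it to a framed $E_2$-algebra $\mathbf L(M)$, the {\em string topology algebra} (Definition \ref{defL}). Its homology is the BV algebra of Chas and Sullivan.

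\bigskip
\noindent{\sc Theorem A.} {\em Counting solutions of Floer's equation on families of genus zero surfaces makes $\mathbf F^\Lambda(T^*M)$ a framed $E_2$-algebra over $R$, whose homology carries the usual pair-of-pants product and BV operator. The map $\Phi^\Lambda$ underlies an equivalence of framed $E_2$-algebras}
\[
\mathbf L(M)\simeq \mathbf F^\Lambda(T^*M).
\]

The action of closed strings on open strings is described by the Swiss cheese operad. Every $E_1$-algebra $A$ is part of a universal Swiss cheese algebra $(Z(A),A)$.

\bigskip
\noindent{\sc Theorem B.} {\em The pair $(\mathbf F^\Lambda(T^*M),\mathbf F^\Omega(T^*M))$ is a Swiss cheese algebra, $\Phi^\Omega$ is an equivalence of $E_1$-algebras, and the resulting morphism of Swiss cheese algebras
\[
(\mathbf F^\Lambda(T^*M),\mathbf F^\Omega(T^*M))\to (Z(A),A)
\]
is an equivalence. In particular, the closed-open map $\mathbf F^\Lambda(T^*M)\to Z(A)$ is an equivalence of $E_2$-algebras.}

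\bigskip
Thus $\Phi^\Lambda$ preserves every invariant of framed $E_2$-algebras. Examples beyond the BV structure are the Massey products, the Dyer-Lashof-Cohen operations for $R=\mathbb F_p$, and the $L_\infty$-structure for $R=\mathbb Q$. We also obtain a purely symplectic statement.

\bigskip
\noindent{\sc Corollary C.} {\em Up to equivalence, the framed $E_2$-algebra $\mathbf F^\Lambda(T^*M)$ depends only on the homotopy type of $M$.}

\bigskip
Section \ref{topo} contains the topological side, Section \ref{floer} the Floer side, and Section \ref{equiv} the comparison. Two technical proofs are postponed to Section \ref{tech} and one to the Appendix. We use the standard Fredholm, orientation, transversality and gluing theory of Floer's equation, in the form recalled in Section \ref{feq}. We do not treat operations with several outputs. We also do not compare our point-set models with those of \cite{AGV24} and \cite{Iri18}. The proof rests on two ideas.

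\paragraph{One operad for the operations and for the comparison maps.}
We let the boundary of a surface carry a map to $M$ and ask the solution to lie over this map. The maps $\Phi^\Lambda$ and $\Phi^\Omega$ then become operations without Floer theoretical inputs, in the same operad as the products. Their compatibility with all other operations is part of the operad action. The only degeneration of surfaces that occurs is the stretching of necks. The limit over Hamiltonians is taken by an operadic Kan extension, an idea from \cite{AGV24}. Moving fibers are combined with Hamiltonians of linear growth also in \cite{BC24}.

\paragraph{Duality in place of cobordisms.}
We never build a cobordism between a Floer operation and an intersection of families of loops. The action of $\mathbf F^\Lambda$ on $\mathbf F^\Omega$ gives an $E_2$-map to $Z(A)$, by a theorem of Thomas \cite{Tho16}. This map is invertible because of Poincar\'e duality and a module identity; on homology, an argument of this kind is due to Ganatra \cite{Gan13}. By an observation of Brav and Rozenblyum \cite{BR23}, the framing is determined by a module together with a circle-invariant generator. We identify this generator at small slope, where for degree reasons there is no room for corrections.

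\section{String topology at the chain level}
\label{topo}

\subsection{Conventions}

Complexes are graded homologically, and $\mathscr D$ is the derived $\infty$-category of $R$. We write $R[Y]$ for the chains on a space $Y$, and $E$ for $R$ placed in degree $-n$. Operads are colored and symmetric. Operads in simplicial sets are regarded as $\infty$-operads, and their algebras take values in $\mathscr D$.

Restriction along a map of operads $f:\mathscr Q\to\mathscr Q'$ has a left adjoint $f_!$, the operadic Kan extension. By \cite[Section 3.1.3]{Lur17},
\begin{equation}
\label{kan}
f_!X(x)=\colim X(y_1)\otimes\dots\otimes X(y_l),
\end{equation}
the colimit being over the $\infty$-category of lists $(y_1,\dots,y_l)$ of colors of $\mathscr Q$ together with an operation in $\mathscr Q'(fy_1,\dots,fy_l;x)$.

\subsection{Disks with labelled boundary}
\label{operads}

Let $D_\cc\subset\C$ be the closed unit disk and $D_\oo$ its closed upper half. We define an operad $\mathscr O$ with colors $\cc$ (closed), $\oo$ (open) and $\hh$ (hole). The only operation with output $\hh$ is the identity. An operation with output $x\in\{\cc,\oo\}$ consists of the following data.
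\begin{enumerate}
\item Finitely many disjoint closed disks with smooth boundary in the interior of $D_x$. These {\em holes} are the inputs of color $\hh$. We denote by $\Sigma$ the plane (if $x=\cc$) or the closed upper half-plane (if $x=\oo$), with the interiors of the holes removed.
\item Finitely many smooth embeddings $f_i:D_{x_i}\to D_x\cap\Sigma$, holomorphic in the interior and with disjoint images. The set $f_i^{-1}(\partial\Sigma)$ is empty if $x_i=\cc$ and is $[-1,1]$ if $x_i=\oo$. The map $f_i$ is an input of color $x_i$.
\item A smooth {\em label} $\gamma:\partial\Sigma\to M$, equal to $q_0$ near the images of the $f_i$ and near $\{|z|\geq1\}$.
\end{enumerate}
A $d$-simplex of $\mathscr O$ is a smooth family of such data over $\Delta^d$. To compose, one inserts a configuration, with its holes and its label, by means of $f_i$. Since distinct inputs are disjoint, permutations of the inputs act freely on simplices.

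Let $\mathscr F\subset\mathscr O$ be the full suboperad on the color $\cc$. By shrinking and linearizing the embeddings, one sees that the map $(f_i)\mapsto(f_i(0),\arg f_i'(0))$ is a weak equivalence from the operations of arity $l$ to $\Conf_l(\C)\times(S^1)^l$. So $\mathscr F$ is equivalent to its suboperad of framed little disks, and a framed $E_2$-algebra is the same as an $\mathscr F$-algebra.

Next we define an operad $\mathscr A^M$ with colors $\cc,\oo,\hh$ and $\mm$ (module). It comes with a map $\iota:\mathscr A^M\to\mathscr O$ which sends $\mm$ to $\cc$ and is injective on each space of operations.
\begin{itemize}
\item The operations with output $\cc$ or $\oo$ have only inputs of colors $\cc$ and $\oo$, of the form $z\mapsto b+rz$ with $r>0$.
\item The operations with output $\mm$ have inputs of colors $\cc$ and $\oo$ of the form $z\mapsto b\,e^{-irz}$, with $b\in\C^*$ and $r>0$. They have exactly one further input. This is either a hole $\{|z|\leq\rho\}$ or a map $z\mapsto bz$, which gets the color $\mm$.
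\end{itemize}
These classes of embeddings are closed under the relevant compositions. Let $\mathscr A\subset\mathscr A^M$ be the suboperad where all labels are equal to $q_0$. Its part on the colors $\cc,\oo$ is the unital Swiss cheese operad $\mathscr{SC}$. Its part $\mathscr K$ on the colors $\cc,\mm$ is the Kontsevich-Soibelman operad of little disks on a cylinder. We have $\mathscr K(\mm;\mm)\simeq S^1$, so the value of a $\mathscr K$-algebra at $\mm$ carries a circle action.

\subsection{Hochschild complexes and loop spaces}

Given an $\mathscr{SC}$-algebra $(B,A)$, place $E$ in the color $\hh$ and take the Kan extension to $\mathscr A$. We denote the result by $T(B,A)$. Its values at $\cc,\oo,\hh$ are $B,A,E$. By (\ref{kan}), its value at $\mm$ is the factorization homology of $(B,A)$ over the annulus $S^1\times[0,1)$, tensored with $E$. We use the following known results; see also \cite{AF19} for the $\infty$-categorical language.

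\begin{thm}
\label{known}
Let $A$ be an $E_1$-algebra and set $Z(A)=\mathrm{RHom}_{A^e}(A,A)$.
\begin{enumerate}
\item[(i)] {\em (Thomas \cite{Tho16})} The action of $Z(A)$ on the bimodule $A$ extends to an $\mathscr{SC}$-algebra $(Z(A),A)$, which is final among the $\mathscr{SC}$-algebras with open part $A$.
\item[(ii)] {\em (Horel \cite{Hor17})} For every $\mathscr{SC}$-algebra $(B,A)$, the configurations without closed inputs induce a natural equivalence
\[
\Bigl(\int_{S^1}A\Bigr)\otimes E\;\simeq\; T(B,A)(\mm).
\]
\end{enumerate}
\end{thm}

Cutting the annulus into two sectors and applying excision gives $\int_{S^1}A\simeq A\otimes_{A^e}A$. A closed input placed in one sector acts on the corresponding factor $A$. Hence the action of $Z(A)$ on $T(Z(A),A)(\mm)$ by a point of the connected space $\mathscr K(\cc,\mm;\mm)$ is the cap product of Hochschild cochains with Hochschild chains.

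Let $U$ be the free $\mathscr A^M$-algebra on $E$ placed in the color $\hh$. The spaces $\mathscr A^M(\,;\oo)$ and $\mathscr A^M(\hh;\mm)$ are models of $\Omega M$ and $\Lambda M$, so
\[
U(\cc)=R,\qquad U(\oo)=R[\Omega M],\qquad U(\mm)=R[\Lambda M]\otimes E.
\]
From now on $A$ denotes $U(\oo)$. Its $E_1$-structure is concatenation, and the circle acts on $U(\mm)$ by rotating loops.

\begin{lem}
\label{napd}
The counit $T(R,A)\to U$ is an equivalence of $\mathscr A$-algebras.
\end{lem}

\begin{proof}
Only the color $\mm$ needs checking. By Theorem \ref{known} (ii), the map there is obtained by applying $R[\,\cdot\,]\otimes E$ to the map $\int_{S^1}\Omega M\to\Lambda M$ which extends by $q_0$ the loops placed on disjoint intervals. Since $M$ is connected, this is an equivalence by nonabelian Poincar\'e duality \cite[Theorem 5.5.6.6]{Lur17}.
\end{proof}

The morphism $(R,A)\to(Z(A),A)$ now yields circle-equivariant equivalences
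\begin{equation}
\label{ident}
U(\mm)\simeq T(R,A)(\mm)\simeq T(Z(A),A)(\mm).
\end{equation}
They make $(Z(A),U(\mm))$ a $\mathscr K$-algebra. Constant loops are fixed by rotation, so the fundamental class defines an equivariant map
\[
[M]:R\to R[M]\otimes E\to U(\mm).
\]

\begin{thm}
\label{pd}
{\em (Poincar\'e duality, \cite{Mal11}; see also \cite{BD19})} The cap product with $[M]$ is an equivalence $Z(A)\to U(\mm)$. On homology it takes the cup product to the loop product.
\end{thm}

Indeed, the two complexes are the cochains and the shifted chains of $M$ with coefficients in the derived local system $q\mapsto R[\Omega(M,q)]$, and the map is Poincar\'e duality with these coefficients. Only the first assertion enters our proofs.

\subsection{The string topology algebra}

An {\em invariant vector} of a circle module $N$ is an equivariant map $v:R\to N$, where $R$ has the trivial action. A {\em cyclic triple} $(B,N,v)$ is a $\mathscr K$-algebra $(B,N)$ with an invariant vector $v$ of $N$, such that the map $B\to N$, $a\mapsto a\cdot v$, is an equivalence. An $\mathscr F$-algebra $B$ gives the cyclic triple $(B,B,1)$ by restriction along $\iota$. Here $1$ is the empty configuration, which is fixed by rotations.

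\begin{prop}
\label{triples}
The functor $B\mapsto(B,B,1)$ is an equivalence from framed $E_2$-algebras to cyclic triples.
\end{prop}

This is the decomposition theorem of Brav and Rozenblyum \cite{BR23}. Their formulation is different, so we prove our version in the Appendix. The following definition is their recipe for string topology, applied to Horel's model of the action of Hochschild cochains on Hochschild chains.

\begin{defn}
\label{defL}
The string topology algebra $\mathbf L(M)$ is the framed $E_2$-algebra which corresponds to the cyclic triple $(Z(A),U(\mm),[M])$.
\end{defn}

Its underlying $E_2$-algebra is $Z(A)$ and its underlying circle module is $C_{*+n}(\Lambda M)$. By Theorem \ref{pd}, its homology is the BV algebra of Chas and Sullivan.

\section{Floer complexes and their operations}
\label{floer}

\subsection{The Floer complexes}

Fix a Riemannian metric on $M$. Let $\pi:T^*M\to M$ be the projection, $\lambda=p\,dq$ and $\omega=d\lambda$. We set $\omega(X_H,\cdot)=-dH$ and
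\[
\mathbb A_H(y)=\int \bigl(y^*\lambda-H\,dt\bigr).
\]
All almost complex structures are such that $\omega(\cdot,J\cdot)$ is a metric. Outside a compact set they agree with a fixed one, which satisfies $\lambda\circ J=d|p|$ there. The Cayley transform identifies these structures with a convex set.

Choose numbers $0<w_0<w_1<\cdots$ tending to infinity, none of which is the length of a closed geodesic or of a geodesic loop at $q_0$. We take $w_0$ smaller than the length of every nonconstant closed geodesic. Let $H^j$ be a Hamiltonian on $\T\times T^*M$, where $\T=\mathbb R/\Z$, which equals $w_j|p|$ plus a constant outside a compact set. We assume that its $1$-periodic orbits and its time-one chords from $T^*_{q_0}M$ to itself are non-degenerate.

For generic $J^j=(J^j_t)$ we get the Floer complexes $F(\cc,j)$ of orbits and $F(\oo,j)$ of chords. Each is the direct sum of the orientation lines $o_y$ of its generators, formed over $R$ with background class $\pi^*w_2(M)$ as in \cite{Abo11}. With the indices of \cite[Section 3.1]{AS10}, the degree of an orbit is $|y|=\mu^\Lambda(y)-n$ and that of a chord is $|y|=\mu^\Omega(y)$. For the small slope $w_0$, the usual reduction to Morse theory gives
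\begin{equation}
\label{small}
H_*F(\cc,0)\cong H^{-*}(M;R).
\end{equation}

\subsection{The Floer equation with moving boundary conditions}
\label{feq}

An operation of $\mathscr O$ determines the Riemann surface $S=\Sigma\setminus\{f_i(0)\}$. Its input ends are the sets $f_i(D_{x_i}\setminus\{0\})$ and its output end is $\{|z|\geq1\}$. On them we use the coordinates $(s,t)$ defined by $z=e^{-2\pi(s+it)}$ for the color $\cc$ and by $z=-e^{-\pi(s+it)}$ for the color $\oo$, where on an input end $z$ is the argument of $f_i$. So $s\geq0$ on inputs and $s\leq0$ on the output.

Assign an index $j$ to each end. A {\em Floer datum} is a pair $(K,J)$, where $K$ is a one-form on $S$ with values in $C^\infty(T^*M)$ and $J$ is a family of almost complex structures parametrized by $S$, such that:
\begin{enumerate}
\item[(F1)] on an end of index $j$ we have $(K,J)=(H^j_t\,dt,J^j_t)$;
\item[(F2)] outside a compact subset of $T^*M$, $J$ is the fixed structure and $K=|p|\beta+\beta'$, where the one-forms $\beta,\beta'$ on $S$ satisfy
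\[
d\beta\leq0,\qquad \beta(\xi)\geq|d\gamma(\xi)|\quad\text{for positively oriented }\xi\in T\partial S.
\]
\end{enumerate}
For a given operation and given indices, the Floer data form a convex set, which may be empty. We consider maps $u:S\to T^*M$ which solve
\begin{equation}
\label{floereq}
(du-X_K)^{0,1}=0,\qquad \pi\circ u|_{\partial S}=\gamma,
\end{equation}
and converge to generators $y_1,\dots,y_l$ at the inputs and $y_0$ at the output.

Near a boundary point, a family of cotangent lifts of diffeomorphisms of $M$ turns the boundary condition into a fixed fiber. So the usual theory applies; see \cite[Sections 8, 9 and 11]{Sei08}, \cite[Section 8.1]{FOOO09} and \cite{Abo11}. We use the following facts from it, for single surfaces and for families.
\begin{enumerate}
\item[(S1)] If there are $h$ holes, the linearization of (\ref{floereq}) is Fredholm of index $|y_1|+\dots+|y_l|-|y_0|-nh$.
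\item[(S2)] The linearized boundary condition is the restriction of the oriented bundle $(\pi\circ u)^*T^*M$, which is defined on all of $S$. So it has a canonical relative spin structure with background class $\pi^*w_2(M)$. An orientation of the determinant line therefore induces an isomorphism
\[
o_{y_1}\otimes\dots\otimes o_{y_l}\otimes E^{\otimes h}\to o_{y_0}.
\]
It is continuous in families and compatible with gluing and, with Koszul signs, with permutations. The factor $E$ of a hole is the line of parity $n$ contributed by its boundary circle, trivialized by the orientation of $M$.
\item[(S3)] Solutions become regular after a generic compactly supported perturbation of $K$.
\item[(S4)] Two regular rigid solutions with a common limit can be glued for every large neck length. The glued solutions are regular, and they account for all solutions close to the broken one.
\end{enumerate}
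The inequalities in (F2) give compactness. The following result is proved in Section \ref{compsec}.

\begin{prop}
\label{compact}
Consider compact families of surfaces with Floer data, possibly with compactly supported perturbations of $K$, and the surfaces obtained by gluing a bounded number of them along necks of any length. The solutions of (\ref{floereq}) on these surfaces stay in a fixed compact set and have bounded energy. Every sequence of them has a subsequence converging to a broken solution without bubbles.
\end{prop}

\subsection{The operad of Floer data}

Let $\overline{\mathscr P}$ have the colors $(\cc,j)$, $(\oo,j)$ for $j\geq0$, and $\hh$. Its simplices are the simplices of $\mathscr O$ with output $\cc$ or $\oo$, equipped with a smooth family of Floer data for which the compact set in (F2) is uniform. By (F1), Floer data glue smoothly under composition. Let $\mathscr P$ be the operad obtained by adding a new, disjoint identity for each color, and let $\varpi:\mathscr P\to\mathscr O$ be the forgetful map. The following result is proved in Section \ref{algsec}.

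\begin{prop}
\label{algebra}
The complexes $F(\cc,j)$, $F(\oo,j)$ and $F(\hh)=E$ form a $\mathscr P$-algebra $F$, defined over $\Z$. A cycle of $\overline{\mathscr P}$ acts on homology by counting the rigid solutions of a generic perturbation of (\ref{floereq}) over this cycle.
\end{prop}

Let $\delta_\ell$ be the unary operation $z\mapsto e^{-\ell}z$ of $\mathscr O$, in either color, and set $\delta=\delta_1$. It is homotopic to the identity. Since $w_j<w_{j+1}$, we can lift $\delta$ to operations $k_j:(x,j)\to(x,j+1)$ of $\overline{\mathscr P}$. These act by the continuation maps.

\begin{lem}
\label{limit}
For every list $\mathbf y$ of colors of $\mathscr P$ and for $x\in\{\cc,\oo\}$, the map $\varpi$ induces a weak equivalence
\[
\colim_j\,\bigl(\mathscr P(\mathbf y;(x,j)),\,k_j\bigr)\longrightarrow
\colim\,\bigl(\mathscr O(\varpi\mathbf y;x),\,\delta\bigr)\simeq\mathscr O(\varpi\mathbf y;x).
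\]
\end{lem}

\begin{proof}
We first claim that for every simplex $\sigma$ of $\mathscr O(\varpi\mathbf y;x)$, the simplex $\delta\circ\sigma$ carries Floer data whenever the output index is large. It is enough to find $\beta$. The complement $S^\circ$ of the ends is open, connected and non-empty. Choose a one-form $\beta_0$ which is closed near the input ends, has the prescribed value on them, vanishes near the output end, and satisfies the boundary inequality. This is possible because $d\gamma$ has compact support in $\partial S\cap S^\circ$.

Let $\beta_1=\chi(|z|)\,dt$, where $t$ is the output coordinate and $\chi$ increases from $0$ near $[0,1/e]$ to $1$ near $[1,\infty)$. Then $d\beta_1\leq0$ and $\int d\beta_1=-1$. Set $C=\int d\beta_0$. The two-form $d\beta_0+C\,d\beta_1$ has compact support in $S^\circ$ and integral zero. So it equals $d\alpha$, where $\alpha$ has compact support in $S^\circ$ and vanishes on $T\partial S$. The form
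\[
\beta=\beta_0-\alpha+w_j\beta_1
\]
satisfies $d\beta=(w_j-C)\,d\beta_1$, which is non-positive for large $j$. All choices can be made smoothly over the simplex, and the claim follows.

Let $\mathscr O_j\subset\mathscr O(\varpi\mathbf y;x)$ be the image of $\overline{\mathscr P}(\mathbf y;(x,j))$. The pull-back of $\overline{\mathscr P}(\mathbf y;(x,j))$ to any simplex of $\mathscr O_j$ has a section, and by convexity it deforms linearly onto this section. A map of simplicial sets whose pull-backs to all simplices are weakly contractible is a weak equivalence. So $\overline{\mathscr P}(\mathbf y;(x,j))\to\mathscr O_j$ is one.

By the claim, for every $\sigma$ and $j$ the simplex $\delta^i\circ\sigma$ lies in $\mathscr O_{j+i}$ for large $i$. Hence the sequence $(\mathscr O_j,\delta)$ has the same colimit as $(\mathscr O(\varpi\mathbf y;x),\delta)$. Finally, an added identity occurs for at most one value of $j$ and does not affect the colimit.
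\end{proof}

\subsection{The Floer algebra}

We define the {\em Floer algebra} to be the $\mathscr O$-algebra $X=\varpi_!F$, and we set
\[
\mathbf F^\Lambda(T^*M)=X(\cc),\qquad \mathbf F^\Omega(T^*M)=X(\oo).
\]

\begin{prop}
\label{values}
We have $X(\hh)=E$ and $X(x)\simeq\colim_jF(x,j)$ for $x\in\{\cc,\oo\}$, where the colimit is taken along the continuation maps.
\end{prop}

\begin{proof}
The first assertion is immediate from (\ref{kan}). Since $\delta$ is an equivalence, the sequence $(x,0)\to(x,1)\to\cdots$ lifts to the indexing category of (\ref{kan}). The space of maps from an object $(\mathbf y,\phi)$ to its $j$-th term is a homotopy fiber of $\mathscr P(\mathbf y;(x,j))\to\mathscr O(\varpi\mathbf y;x)$. By Lemma \ref{limit}, the colimit of these spaces over $j$ is contractible. So the sequence is cofinal, by \cite[Theorem 4.1.3.1]{Lur09}.
\end{proof}

Restriction to $\mathscr F$ makes $\mathbf F^\Lambda(T^*M)$ a framed $E_2$-algebra. Restriction to $\mathscr{SC}$ gives the Swiss cheese algebra of Theorem B. The unit $F\to\varpi^*X$ is a morphism of $\mathscr P$-algebras. Hence a cycle of $\mathscr O$ acts on homology as follows: one lifts it to $\mathscr P$ by Lemma \ref{limit} and counts solutions. For a point of $\mathscr F(\cc,\cc;\cc)$ and for the circle in $\mathscr F(\cc;\cc)$, these are the usual definitions of the pair-of-pants product and of the BV operator \cite{Abo15}.

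\section{The equivalence between the two algebras}
\label{equiv}

\subsection{The chain maps $\Phi^\Lambda$ and $\Phi^\Omega$}

Since $U$ is free, the identity of $E$ extends to a morphism of $\mathscr A^M$-algebras
\[
\Phi:U\to\iota^*X.
\]
We denote its components at $\mm$ and $\oo$ by $\Phi^\Lambda$ and $\Phi^\Omega$. By the above description, on homology they count solutions of (\ref{floereq}) on a half-cylinder or a half-plane whose boundary lies over a given cycle of loops.

\begin{prop}
\label{additive}
The maps $\Phi^\Lambda$ and $\Phi^\Omega$ are equivalences of complexes.
\end{prop}

\begin{proof}
We adapt the argument of \cite[Section 3]{AS06} to linear Hamiltonians, treating both cases at once. By the usual cobordism and continuation arguments, the maps induced on homology depend neither on the Floer data nor on the sequence $H^j$. So we may choose these conveniently.

Let $\Gamma$ be the space of smooth free loops, or of smooth paths $[0,1]\to M$ with both ends at $q_0$. In the first case let $S=\{|z|\geq1/2\}$ and $\theta=t:S\to\T$. In the second case let $S$ be the upper half-plane, and let $\theta:S\to[0,1]$ be a smooth function which equals $t$ near the output end and is non-decreasing along $\partial S$. The map $\gamma\mapsto\gamma\circ\theta|_{\partial S}$ is a weak equivalence from $\Gamma$ to the space of labels. If $w_j\geq\max|\gamma'|$, then $K=H^j_\theta\,d\theta$ and $J=J^j_\theta$ form a Floer datum.

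\medskip\noindent{\em The Hamiltonians.}
Choose a smooth $V:\T\times M\to(0,1)$ such that
\[
\mathbb S(\gamma)=\int_0^1\Bigl(\frac12|\gamma'|^2-V(t,\gamma)\Bigr)dt
\]
is Morse on the $W^{1,2}$-completion of $\Gamma$. This functional is smooth, bounded from below and satisfies the Palais-Smale condition. Its open sublevels are weakly equivalent to their subsets $\Gamma^a=\{\gamma\in\Gamma\mid\mathbb S(\gamma)<a\}$. Its critical points $\gamma$ correspond to the orbits or chords $y_\gamma$ of $\frac12|p|^2+V$. The action of $y_\gamma$ is $\mathbb S(\gamma)$, and its index $\mu^\Lambda$ or $\mu^\Omega$ is the Morse index of $\gamma$.

Take large numbers $r_j$ with $r_{j+1}\geq r_j+3$, and set
\[
H^j=h_j(|p|)+\chi(|p|-r_j)\,V .
\]
Here $h_j$ is convex, $h_j(r)\leq r^2/2$ with equality for $r\leq r_j+1$, and $h_j$ is affine of admissible slope $w_j\in(r_j+1,r_j+2)$ for $r\geq r_j+2$. The function $\chi$ equals $1$ on $(-\infty,0]$, decreases strictly on $[0,1]$ and vanishes afterwards. Then $H^j\leq H^{j+1}$.

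Along an orbit of $H^j$, the function $|p|$ varies by at most $\max|\nabla V|$ in unit time. Since $rh_j'-h_j$ is non-decreasing, an orbit which meets $\{|p|\geq r_j\}$ has action at least $r_j^2/2-O(r_j)$. We make these orbits non-degenerate by a small perturbation in $\{r_j<|p|<r_j+3\}$ which keeps the sequence increasing. For each $b$ and large $j$, the generators of action less than $b$ are then exactly the $y_\gamma$ with $\mathbb S(\gamma)<b$. Moreover,
\begin{equation}
\label{fenchel}
p(v)-H^j(t,q,p)\leq\frac12|v|^2-V(t,q)\qquad\text{if }|v|\leq r_j/4 .
\end{equation}
This is clear for $|p|\leq r_j$, while for $|p|\geq r_j$ the left-hand side is at most $1-r_j^2/4$.

\medskip\noindent{\em The filtration.}
Assume that $|\gamma'|\leq r_j/4$. Let $u$ be any map which satisfies the boundary condition and converges exponentially to $y$, and set $Du=du-X_K$. Stokes' theorem and (\ref{fenchel}) give
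\begin{equation}
\label{energy}
\begin{split}
\frac12\int_S\bigl(|Du^{1,0}|^2-|Du^{0,1}|^2\bigr)
&=\int_{\partial S}\bigl(u^*\lambda-H^j_\theta(u)\,d\theta\bigr)-\mathbb A_{H^j}(y)\\
&\leq\mathbb S(\gamma)-\mathbb A_{H^j}(y).
\end{split}
\end{equation}
In particular, solutions satisfy $\mathbb A_{H^j}(y)\leq\mathbb S(\gamma)$. This persists for monotone interpolations between $H^j$ and $H^{j+1}$. It also persists, up to an arbitrarily small error, under small perturbations of the data. So for regular values $a<b$ we obtain homomorphisms
\[
\Phi^{a,b}:H_*(\Gamma^b,\Gamma^a)\to\colim_jHF^{(a,b)}(H^j),
\]
whose target is built from the generators with action in $(a,b)$. They are compatible with the exact sequences of triples. By the five lemma and a limit $b\to\infty$, it suffices to prove that $\Phi^{a,b}$ is an isomorphism when $(a,b)$ is a small interval around a single critical value.

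\medskip\noindent{\em One critical level.}
In this case $H_*(\Gamma^b,\Gamma^a)$ is free, with one generator $[B_\gamma]$ for each critical point $\gamma$ on this level. Here $B_\gamma\subset\Gamma$ is a small smooth disk through $\gamma$, tangent to a maximal negative subspace of the Hessian, on which $\mathbb S$ has a strict maximum at $\gamma$. By (\ref{energy}), a solution over a point of $B_\gamma$ whose limit has action in $(a,b)$ lies over $\gamma$ and has $Du=0$. So it is $u=y_\gamma\circ\theta$.

By (S1), the problem parametrized by $B_\gamma$ has index zero at this solution. Let $(\xi,\zeta)$, with $\xi\in T_\gamma B_\gamma$, be in the kernel of its linearization, and let $\nabla^K\zeta$ be the derivative of $Du$ in the direction $\zeta$. Then $(\nabla^K\zeta)^{0,1}=0$. Expanding (\ref{energy}) to second order along a path of maps tangent to $(\xi,\zeta)$, we find
\[
\int_S|\nabla^K\zeta|^2\leq d^2\mathbb S(\gamma)[\xi,\xi].
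\]
Hence $\xi=0$ and $\zeta$ is parallel. On the output end $\zeta$ is independent of $s$ and decays, so $\zeta=0$. The solution is therefore regular, and it survives small perturbations as the only one. Thus $[B_\gamma]$ is sent to $\pm y_\gamma$ for every large $j$, and $\Phi^{a,b}$ is an isomorphism.
\end{proof}

\subsection{The unit and the fundamental class}

The next result is the step which controls the framing. It compares two vectors equivariantly, which is stronger than comparing their homology classes.

\begin{prop}
\label{unit}
The invariant vectors $\Phi^\Lambda\circ[M]$ and $1$ of $X(\cc)$ are equivariantly homotopic up to sign.
\end{prop}

\begin{proof}
All constructions are defined over $\Z$, so we may take $R=\Z$. Let $\mathscr T\subset\mathscr O$ be the suboperad on the colors $\cc,\hh$ which consists of the maps $z\mapsto bz$, the empty configuration, and the single holes $\{|z|\leq\rho\}$ with an arbitrary constant label. The circle action on $X(\cc)$ and both invariant vectors are determined by the $\mathscr T$-algebra $X|_{\mathscr T}$.

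Let $\mathscr T_0\subset\mathscr P$ consist of the operations over $\mathscr T$ which involve only the colors $(\cc,0)$ and $\hh$. For every simplex $\sigma$ of $\mathscr T$ with output $\cc$, the simplex $\delta\circ\sigma$ lifts to $\mathscr T_0$. Indeed, one takes $\beta=w_0\beta_1$ for the empty configuration, with $\beta_1$ as in the proof of Lemma \ref{limit}, and $\beta=w_0\,dt$ in the other two cases.

Let $X_0$ be the Kan extension of $F|_{\mathscr T_0}$ to $\mathscr T$. The proofs of Lemma \ref{limit} and Proposition \ref{values} apply with the constant sequence $(\cc,0)\to(\cc,0)\to\cdots$. Its continuation maps are quasi-isomorphisms, so $X_0(\cc)\simeq F(\cc,0)$. Adjunction gives a morphism $X_0\to X|_{\mathscr T}$ which is the identity on $E$. Hence both invariant vectors come from invariant vectors of $X_0(\cc)$.

By (\ref{small}), $X_0(\cc)$ has no homology in positive degrees and $H_0X_0(\cc)\cong\Z$. So the space of maps $\Z\to X_0(\cc)$ is the discrete set $\Z$, and so is its space of homotopy fixed points. Therefore $X(\cc)$ has an invariant vector $g$ with
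\[
1\simeq\alpha g,\qquad\Phi^\Lambda\circ[M]\simeq\alpha'g
\]
equivariantly, for some integers $\alpha,\alpha'$.

By Proposition \ref{additive}, evaluation of loops gives a homomorphism
\[
\varepsilon:H_0X(\cc)\cong H_n(\Lambda M)\to H_n(M)=\Z
\]
with $\varepsilon(\Phi^\Lambda[M])=1$. Hence $\alpha'=\pm1$. In the ring $H_*X(\cc)$ we also have $\Phi^\Lambda[M]=\alpha\,g\cdot\Phi^\Lambda[M]$. Applying $\varepsilon$ gives $\alpha=\pm1$.
\end{proof}

If the sign is negative, we define $\Phi$ by $-\mathrm{id}_E$ in place of $\mathrm{id}_E$. This changes $\Phi^\Lambda$ by an overall sign. From now on, $\Phi^\Lambda\circ[M]\simeq1$.

\subsection{Proof of Theorems A and B}

Set $B=X(\cc)$. By Proposition \ref{additive}, $\Phi^\Omega$ is an equivalence of $E_1$-algebras. We use $\Phi$ to identify $X(\oo)$ with $A$ and $X(\hh)$ with $E$. Then $\Phi$ and Theorem \ref{known} (i) give morphisms of $\mathscr{SC}$-algebras
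\[
(R,A)\longrightarrow(B,A)\xrightarrow{(\kappa,\mathrm{id})}(Z(A),A).
\]
By finality, their composition is the morphism used in (\ref{ident}). We obtain a commutative diagram of $\mathscr A$-algebras, in which the vertical arrows are counits:
\[
\begin{CD}
T(R,A)@>>>T(B,A)@>>>T(Z(A),A)\\
@VVV @VV{\epsilon}V\\
U@>{\Phi}>>\iota^*X.
\end{CD}
\]
At the color $\mm$, the two upper arrows are equivalences by Theorem \ref{known} (ii), the left one by Lemma \ref{napd}, and the lower one by Proposition \ref{additive}. So $\epsilon$ is an equivalence at $\mm$. At the other colors it is the identity.

Inverting $\epsilon$ and restricting to $\mathscr K$, we get a morphism of $\mathscr K$-algebras
\[
(\kappa,\psi):(B,B)\to(Z(A),U(\mm)),
\]
where the target is written by means of (\ref{ident}). By the diagram, $\psi$ is an equivariant inverse of $\Phi^\Lambda$. By Proposition \ref{unit}, it takes $1$ to $[M]$. So $(\kappa,\psi)$ is a morphism of cyclic triples
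\begin{equation}
\label{final}
(B,B,1)\to(Z(A),U(\mm),[M]).
\end{equation}
In particular, the square
\[
\begin{CD}
B@>{a\mapsto a\cdot1}>>B\\
@V{\kappa}VV @VV{\psi}V\\
Z(A)@>{\cap[M]}>>U(\mm)
\end{CD}
\]
commutes. The upper and right arrows are equivalences, and so is the lower one by Theorem \ref{pd}. Hence $\kappa$ is an equivalence, which proves Theorem B.

Now (\ref{final}) is an equivalence of cyclic triples. By Proposition \ref{triples}, it comes from an equivalence of framed $E_2$-algebras $\mathbf F^\Lambda(T^*M)\simeq\mathbf L(M)$, whose inverse has underlying map $\Phi^\Lambda$. This proves Theorem A. It also shows that the framed $E_2$-algebra $\mathbf F^\Lambda(T^*M)$ does not depend on the auxiliary choices. \qed

\begin{proof}[Proof of Corollary C]
A homotopy equivalence $M\to M'$ of closed connected oriented manifolds may be taken smooth and based. Composing labels with it gives an equivalence $U\to U'$ of $\mathscr A$-algebras, which takes constant loops to constant loops and hence $[M]$ to $\pm[M']$. The sign is absorbed by the automorphism $-\mathrm{id}_E$. The two cyclic triples are thus equivalent, so $\mathbf L(M)\simeq\mathbf L(M')$, and Theorem A applies.
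\end{proof}

\section{Compactness and coherent perturbations}
\label{tech}

\subsection{Proof of Proposition \ref{compact}}
\label{compsec}

We use the integrated maximum principle of Abouzaid and Seidel \cite[Lemma 7.2]{ASe10}, with one extra boundary term. Choose $\rho_0$ such that all generators lie in $\{|p|<\rho_0\}$ and all data have the form (F2) on $\{|p|\geq\rho_0\}$. Let $u$ be a solution and $r=|p|\circ u$. Let $\rho>\rho_0$ be a regular value of $r$ and of $r|_{\partial S}$.

The set $S'=\{r\geq\rho\}$ is a compact surface with corners. On it $Du=du-X_{|p|}\otimes\beta$. Since $d\beta\leq0$,
\[
\frac12\int_{S'}|Du|^2=\int_{S'}(u^*\omega-dr\wedge\beta)\leq\int_{\partial S'}(u^*\lambda-r\beta).
\]
Let $\xi$ be a positively oriented tangent vector of $\partial S'$. On $\partial S$ the boundary condition and (F2) give
\[
u^*\lambda(\xi)=p(d\gamma(\xi))\leq r\,|d\gamma(\xi)|\leq r\beta(\xi).
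\]
On $\{r=\rho\}$ we use the identities $\lambda(X_{|p|})=|p|$ and $\lambda\circ J=d|p|$, together with the equation $J\,Du(\xi)=Du(i\xi)$. They give
\[
(u^*\lambda-r\beta)(\xi)=\lambda(Du(\xi))=-dr(i\xi)\leq0,
\]
because $i\xi$ points into $S'$. So $Du=0$ on $S'$, and therefore $dr=0$ on $S'$. As $\rho$ is a regular value, the level $\{r=\rho\}$ is empty. Since $S$ is connected and $r<\rho$ far out on the ends, $S'$ is empty. Hence $r\leq\rho_0$.

The energy of $u$ is $\sum_i\mathbb A(y_i)-\mathbb A(y_0)$, plus the integral of the curvature of $K$, plus the integral of $u^*\lambda-K(u)$ over $\partial S$. The two integrands vanish on the ends and necks, outside the supports of the perturbations. Elsewhere they are uniformly bounded, since $r\leq\rho_0$ and $|u^*\lambda|\leq\rho_0|d\gamma|$ along $\partial S$. So the energy is bounded.

A blow-up of the gradient would produce, by rescaling, a nonconstant holomorphic sphere, or a nonconstant holomorphic disk with boundary on a single fiber. Neither exists, because $\omega=d\lambda$ and $\lambda$ vanishes on the fibers. The last assertion now follows from Floer's compactness theorem. \qed

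\subsection{Proof of Proposition \ref{algebra}}
\label{algsec}

We construct a strict action of the Boardman-Vogt resolution of the chains on $\mathscr P$ (see \cite{BM07}), reading the lengths of edges as lengths of necks.

\paragraph{The resolution.}
Let $C_*$ denote unnormalized chains. The shuffle map makes $C_*\mathscr P$ a dg operad. A {\em decorated tree} $\tau$ is a rooted tree each of whose vertices $v$ carries a simplex $\sigma_v$ of $\overline{\mathscr P}$, of dimension $d_v$. The inputs of $\sigma_v$ correspond to the incoming edges of $v$, of which there may be none, and colors match along edges. Permutations of inputs act freely on simplices, so a decorated tree has no nontrivial automorphism, even if its leaves are left unnumbered.

Let $I(\tau)$ be the set of internal edges, and set
\[
Q_\tau=\prod_v\Delta^{d_v}\times[0,\infty]^{I(\tau)}.
\]
The facets of $Q_\tau$ are of three kinds.
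\begin{enumerate}
\item[(i)] One $\sigma_v$ is replaced by one of its faces.
\item[(ii)] An edge $\epsilon$ between $v$ and $v'$ has length $\ell_\epsilon=0$. The shuffle triangulation of $\Delta^{d_v}\times\Delta^{d_{v'}}$ divides this facet into the cells of decorated trees in which $\epsilon$ is contracted.
\item[(iii)] An edge has length $\infty$. This facet is $Q_{\tau'}\times Q_{\tau''}$, where $\tau'$ and $\tau''$ are obtained by cutting the edge.
\end{enumerate}
Let $\mathscr W$ be the free graded operad on the oriented cells $Q_\tau$, with the differential given by these facets. It is the cobar-bar construction of $C_*\overline{\mathscr P}$. There is a map of dg operads $\mathscr W\to C_*\mathscr P$ which sends a tree with one vertex to its simplex and all other generators to zero.

This map is a quasi-isomorphism. Indeed, apart from the identities, $\mathscr W$ has a basis of decorated trees whose internal edges are marked finite or infinite. Filter by the number of vertices. In the associated graded complex, an undecorated tree contributes the coinvariants, under its automorphism group, of a tensor product. The factors are the chain complexes at its vertices, and one copy of the acyclic cellular complex of $([0,\infty],\{0\})$ for each internal edge. The group acts freely on the decorations, so the contribution is acyclic if there is an internal edge. What remains is $C_*\overline{\mathscr P}$.

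The operad $\mathscr W$ is cofibrant, since it is built by attaching free orbits of generators in order of dimension. Hinich's theorem \cite[Theorem 4.1.1]{Hin15} applies to a cofibrant dg operad with a quasi-isomorphism to the chains of a simplicial operad $\mathscr P$. It says that the dg algebras over it, up to quasi-isomorphism, form the $\infty$-category of $\mathscr P$-algebras in $\mathscr D$. So it suffices to make $F$ a $\mathscr W$-algebra.

\paragraph{Perturbations.}
Let $Q_\tau^\circ\subset Q_\tau$ be the set where all lengths are finite. At a point of $Q_\tau^\circ$ we compose the operations at the vertices, inserting at each edge $\epsilon$ the operation $\delta_{\ell_\epsilon}$ with its translation invariant Floer datum. This gives a smooth family of surfaces with Floer data. It agrees on the facets (i) and (ii) with the families of the smaller cells. Letting $\ell_\epsilon\to\infty$ stretches a neck.

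For each decorated tree, up to renumbering of the leaves, we choose a family $P_\tau$ over $Q_\tau^\circ$ of compactly supported perturbations of $K$, with the following properties.
\begin{enumerate}
\item[(a)] $P_\tau$ is continuous, and it is smooth on each piece of a finite decomposition of $Q_\tau^\circ$ into convex polyhedra.
\item[(b)] On the facets (i) and (ii), $P_\tau$ equals the perturbations chosen for the smaller cells.
\item[(c)] There is $L_\tau$ such that, where $\ell_\epsilon\geq L_\tau$, the family $P_\tau$ is obtained by placing $P_{\tau'}$ and $P_{\tau''}$ on the two sides of the neck $\epsilon$.
\item[(d)] For all limits $y_0,\dots,y_l$ for which the space of solutions over $Q_\tau^\circ$ has virtual dimension at most one, the space of solutions over each open face of each piece is regular.
\end{enumerate}
We argue by induction on $\dim Q_\tau$. In dimension zero we apply (S3). In general, for large $L$ the conditions (b) and (c) prescribe $P_\tau$ outside the interior of the compact polytope
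\[
Q_\tau^L=\prod_v\Delta^{d_v}\times[0,L]^{I(\tau)}.
\]
The prescriptions agree on overlaps. This follows from (b) and (c) for the smaller cells, since shuffle triangulations are associative and compatible with faces.

There are finitely many choices of limits. A broken solution over the facets (iii) has all its components of non-negative virtual dimension, by (d) for the smaller cells. In the range of (d), it can therefore occur only in virtual dimension one, and it then consists of exactly two rigid components lying over interiors of pieces. By Proposition \ref{compact} and (S4), after enlarging $L$ the condition (d) holds wherever some $\ell_\epsilon\geq L$, including the new faces $\ell_\epsilon=L$.

Now trivialize the family of surfaces smoothly over $Q_\tau^L$. Extend $P_\tau$ from $\partial Q_\tau^L$ along the rays from the barycenter, multiplying by a cut-off function which vanishes near the barycenter. The extension is smooth on the cones over the pieces of the boundary, which gives (a). Finally, add a generic perturbation which vanishes to infinite order on $\partial Q_\tau^L$. By (S3), this achieves (d) on the faces in the interior. No equivariance is required in this step, because $\tau$ has no automorphisms.

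\paragraph{Counting.}
Let $Q_\tau$ act by the sum, over the rigid solutions parametrized by $Q_\tau^\circ$, of the isomorphisms (S2) determined by the orientation of $Q_\tau$. By Proposition \ref{compact} and (d), the sum is finite. By (S1), and because $E$ has degree $-n$, this operation has degree $\dim Q_\tau$.

Consider a space of solutions of dimension one. Over each piece it is an oriented manifold with boundary. The boundary points over a wall between two pieces appear twice, with opposite signs. Those over the facets (i) and (ii) give the actions of the corresponding cells, by (b). By Proposition \ref{compact}, (S4) and (c), the non-compact ends are of two types. The pairs of rigid solutions over a facet (iii) give the composition of the actions of $Q_{\tau'}$ and $Q_{\tau''}$. The breaking of a Floer trajectory at an end of $S$ gives the graded commutator of the Floer differential with the action of $Q_\tau$.

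The signed count of all boundary points and ends is zero. By (S2), this says that the commutator equals the action of $\partial Q_\tau$. Since $\mathscr W$ is free as a graded operad, we have defined a $\mathscr W$-algebra. Trees with one vertex act as stated in the proposition. \qed

\appendix

\section{Appendix - Framed $E_2$-algebras and cyclic triples}

We prove Proposition \ref{triples}. Enlarge $\mathscr K$ to an operad $\mathscr K_\bullet$ by adding the operations with output $\mm$ whose inputs are all of color $\cc$ and of the form $z\mapsto b\,e^{-irz}$, including the empty configuration. The map $\iota$ extends to $\jmath:\mathscr K_\bullet\to\mathscr F$. Shrinking the inputs gives
\begin{equation}
\label{types}
\mathscr K_\bullet(\cc^l;\mm)\simeq\Conf_l(\C^*),\qquad
\mathscr K_\bullet(\cc^l,\mm;\mm)\simeq\Conf_l(\C^*)\times S^1 .
\end{equation}
The proposition is the combination of the following two lemmas.

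\begin{lem}
A $\mathscr K_\bullet$-algebra is the same as a $\mathscr K$-algebra $(B,N)$ together with an invariant vector of $N$.
\end{lem}

\begin{proof}
The empty configuration gives a functor from the first $\infty$-category to the second. Both have a forgetful functor to $\mathscr D\times\mathscr D$ which is conservative, preserves sifted colimits and has a left adjoint. By \cite[Corollary 4.7.3.16]{Lur17}, it suffices to compare the free objects on a pair $(V,V')$.

In the second category, the free object is the $\mathscr K$-algebra freely generated by $V$ and by the circle module $(R[S^1]\otimes V')\oplus R$. At $\cc$, both free objects are the free $E_2$-algebra on $V$. At $\mm$, their summands linear in $V'$ agree. On the remaining summands, the comparison map is induced by the maps
\[
\mathscr K(\cc^l,\mm;\mm)_{hS^1}\to\mathscr K_\bullet(\cc^l;\mm)
\]
which insert the empty configuration. These are equivalences by (\ref{types}).
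\end{proof}

Under this correspondence, the unary operations $\cc\to\mm$ act by $a\mapsto a\cdot v$. So cyclic triples are the $\mathscr K_\bullet$-algebras on which all unary operations act invertibly. We call such algebras {\em local}.

\begin{lem}
The functor $\jmath^*$ is an equivalence from $\mathscr F$-algebras to local $\mathscr K_\bullet$-algebras.
\end{lem}

\begin{proof}
The argument is modelled on the theory of approximations to $\infty$-operads \cite[Section 2.3.3]{Lur17}. Let $\jmath:\mathcal K\to\mathcal F$ be the induced functor between the $\infty$-categories whose objects are finite lists of colors and whose morphisms are lists of operations. We claim that:
\begin{enumerate}
\item[(1)] the homotopy fibers $\mathcal K_{\mathbf y}$ of $\jmath$ are weakly contractible;
\item[(2)] for every $\mathbf x$, the homotopy fibers of $\mathcal K_{/\mathbf x}\to\mathcal F_{/\jmath\mathbf x}$ are weakly contractible.
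\end{enumerate}
These fibers split as products, so we may assume that $\mathbf y$ in (1) and $\mathbf x$ in (2) are single colors. Both $\mathscr K_\bullet(\cc;\mm)$ and $\mathscr K_\bullet(\mm;\mm)$ map by equivalences to $\mathscr F(\cc;\cc)\simeq S^1$. So $\mm$ is a final object of the fiber, which proves (1).

For (2), fix the number $l$ of inputs and order them. The corresponding objects of $\mathcal F_{/\cc}$, with their equivalences, form the space $\Conf_l(\C)$. Since this is an $\infty$-groupoid, it suffices to show that the classifying space of the category lying over it maps to it by an equivalence. If $\mathbf x=\cc$, that category is the space of $l$ little disks, and we are done.

If $\mathbf x=\mm$, we use (\ref{types}). The objects with all inputs of color $\cc$ form the space $\Conf_l(\C^*)$. For each $i$, the objects whose $i$-th input has color $\mm$ form the space $\Conf_{l-1}(\C^*)$. The morphisms from the former to the latter form the space $\Conf_{l-1}(\C^*)\times S^1$, and there are no other non-invertible morphisms. The classifying space is therefore the homotopy pushout of
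\[
\Conf_l(\C^*)\longleftarrow\coprod_{i=1}^l\Conf_{l-1}(\C^*)\times S^1\longrightarrow\coprod_{i=1}^l\Conf_{l-1}(\C^*),
\]
where the left arrow places the $i$-th point near the origin. This is the decomposition of $\Conf_l(\C)$ into the complement of the $l$ disjoint submanifolds $\{z_i=0\}$ and their tubular neighborhoods. So (2) holds.

By \cite[Theorem 4.1.3.1]{Lur09}, claim (2) says that the inclusion of $\mathcal K_{\mathbf y}$ into $\mathcal K\times_{\mathcal F}\mathcal F_{\mathbf y/}$ is initial. Together with (1), this has two consequences.

First, let $Y$ be a local algebra. It defines a functor $\mathcal K\to\mathscr D$, which inverts all morphisms in the fibers $\mathcal K_{\mathbf y}$. Its right Kan extension $\overline Y:\mathcal F\to\mathscr D$ is computed by limits over these weakly contractible fibers. Hence $\overline Y\circ\jmath\simeq Y$.

Second, the categories $\mathcal K\times_{\mathcal F}\mathcal F_{\mathbf y/}$ are weakly contractible, so a functor which satisfies (1) and (2) is cofinal. Both conditions survive base change along the right fibration $\mathcal F_{/\cc}\to\mathcal F$, which changes neither fibers nor slices. So $\mathcal K\times_{\mathcal F}\mathcal F_{/\cc}\to\mathcal F_{/\cc}$ is cofinal.

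Formula (\ref{kan}) now gives
\[
\jmath_!Y(\cc)\simeq\colim_{\mathcal F_{/\cc}}\overline Y\simeq\overline Y(\cc)\simeq Y(\cc).
\]
Thus the unit $Y\to\jmath^*\jmath_!Y$ is an equivalence. The functor $\jmath^*$ is conservative and takes values in local algebras, so the counit is an equivalence as well.
\end{proof}

\end{document}
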